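\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Langlands-Shahidi method for non-generic representations]{On the Langlands-Shahidi method for non-generic representations of GSpin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Langlands-Shahidi method for $GL_m\times GSpin$ to all irreducible admissible representations, generic or not. For split $GSpin$ groups over a $p$-adic field we prove that the resulting $\gamma$-, $L$- and $\epsilon$-factors are Artin factors. The Whittaker functional is replaced by a Jacquet integral with values in the given representation of $GSpin$. This integral has the required uniqueness property once the representation of $GL_m$ is replaced by a Speh representation.
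\end{abstract}

\maketitle

\section{Introduction}

Our aim is to remove the hypothesis of genericity from the equality between Langlands-Shahidi $L$-functions and Artin $L$-functions for split $GSpin$ groups. Let $F$ be a finite extension of $\Q_p$ and $\psi$ a non-trivial character of $F$. Let $G_n$ be the group of $F$-points of the split group $GSpin_c$, where $c\geq 3$ and $n=\lfloor c/2\rfloor$. For irreducible \emph{generic} representations $\sigma$ of $GL_m$ and $\pi$ of $G_n$, Shahidi \cite{S2} defines a Rankin product $L$-function $L(s,\sigma\times\pi)$. Heiermann and Kim \cite[Theorem A]{HK} proved that it is an Artin $L$-function.

Genericity is needed there even to state the result. Shahidi's factors come from the local coefficient, the scalar by which an intertwining operator acts on Whittaker functionals, and a representation induced from a non-generic $\pi$ has no such functional. In Section \ref{LS} we construct a local coefficient for every pair $(\sigma,\pi)$. We extract $\gamma$-, $L$- and $\epsilon$-factors from it by Shahidi's procedure (Definition \ref{def:factors}). The construction is local and uses no parameter of $\pi$. Our main result is the following (Theorem \ref{main}).

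\medskip
\noindent\textbf{Theorem A.} \emph{Let $\pi$ be any irreducible admissible representation of $G_n$. There is a Langlands parameter $\phi_\pi:W_F'\to{}^LG_n$ such that, for every $m$ and every irreducible admissible representation $\sigma$ of $GL_m$,
$$L(s,\sigma\times\pi)=L(s,\phi_\sigma\otimes\phi_\pi),\qquad \epsilon(s,\sigma\times\pi,\psi)=\epsilon(s,\phi_\sigma\otimes\phi_\pi,\psi),$$
and likewise for the $\gamma$-factors. When $\sigma$ and $\pi$ are generic, the left hand sides are Shahidi's factors.}
\medskip

We describe the local coefficient. Let $H$ be the split group $GSpin_{(2m+1)c}$. Let $(U,\psi_U)$ be the unipotent subgroup and character attached to a nilpotent element with $c$ Jordan blocks of size $2m+1$, chosen so that a copy of $G_n$ stabilizes $\psi_U$. Let $\Delta_c(\sigma)$ be the generalized Speh representation of $GL_{mc}$. We induce it, together with $\pi$, from the Levi subgroup $GL_{mc}\times G_n$:
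$$I(s)=|\det|^s\Delta_c(\sigma)\rtimes\pi .$$
Write $\chi$ for the character by which the connected center of $G_n$ acts on $\pi$. Put $R_j=Sym^2$ for even $j$ and $R_j=\wedge^2$ for odd $j$. Theorem A is deduced from the next statement (Theorems \ref{heredity} and \ref{gamma}).

\medskip
\noindent\textbf{Theorem A$'$.} \emph{For every $s$, a Jacquet integral identifies the twisted Jacquet module $I(s)_{U,\psi_U}$ with $\pi$. The standard intertwining operator therefore acts on it by a scalar $C(s,\sigma,\pi,\psi)^{-1}$, and
$$C(s,\sigma,\pi,\psi)=\kappa\cdot\gamma\big(s-\tfrac{c-1}2,\phi_\sigma\otimes\phi_\pi^\vee,\psi\big)\prod_{j=0}^{c-1}\gamma\big(2s-j,R_j(\phi_\sigma)\otimes\chi^{-1},\psi\big).$$
Here $\kappa$ is a monomial in $q^{-s}$ which depends on $\sigma$ and $\pi$ only through their central characters.}
\medskip

The proof follows the plan of \cite{S1,S2}. We first prove an analogue of Rodier's heredity theorem. We then compute the local coefficient of a principal series, and prove a formula of Casselman-Shalika type, by comparing our Jacquet integral with an ordinary one on a Levi subgroup of $H$. The $(U,\psi_U)$-Fourier coefficient of an Eisenstein series gives a global functional equation. We compare it with the one that comes from the transfer of Cai, Friedberg and Kaplan \cite{CFK2}. Finally, the relation between local coefficients and Plancherel measures shows that the local transfer comes from a Langlands parameter for $G_n$.

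The closest earlier extension of Shahidi's theory that we know is due to Friedberg and Goldberg \cite{FG}. They define local coefficients for non-generic representations of some classical groups by means of minimal Bessel models. Our construction needs no model of $\pi$. The use of Speh representations and of their degenerate Whittaker functionals is taken from the generalized doubling method of Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK,CFGoK,CFK1}. That method defines local factors for all $\pi$ through zeta integrals, and our proof shows that its $\gamma$-factors agree with ours. Eisenstein series with our inducing data also occur in the work of Ginzburg and Soudry \cite{GS}.

Parameters for all $\pi$ were constructed by M\oe glin \cite{M} from the stabilization of the twisted trace formula. We obtain them without it, by arguments modelled on those of Gan and Lomel\'\i\ \cite{GL} and of Heiermann \cite{He2}.

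\medskip
\noindent\textbf{Remark.} The case $\chi=1$ gives both theorems for split special orthogonal groups. For even $c$ we specify $\phi_\pi$ only up to conjugation by $GO_{2n}(\C)$, which does not affect the local factors. The local coefficient is defined for the $GSpin$ group of any quadratic space (Remark \ref{nonsplit}), but we prove the formula for it only in the split case.
\medskip

Section \ref{N} fixes the notation, and Section \ref{Pre} states the results that we quote on Speh representations and on functoriality. Section \ref{LS} develops the method. In Section \ref{LP} we prove the equality of $\gamma$-factors, construct the parameters of supercuspidal representations, and then treat the general case.

\section{Notation}\label{N}

Let $q$ be the cardinality of the residue field of $F$, let $W_F'=W_F\times SL_2(\C)$, and put $\nu=|\det|$. We write $\widetilde\sigma$ for the contragredient of $\sigma$ and $\omega_\sigma$ for its central character. The Langlands parameter of an irreducible representation $\sigma$ of $GL_m$ is $\phi_\sigma$. For a representation $\phi$ of $W_F'$ put $\phi^{ss}(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. The Artin factor $\gamma(s,\phi,\psi)$ depends only on $\phi^{ss}$. Let $S_a$ be the irreducible representation of $SL_2(\C)$ of dimension $a$. For any representation $X$, the Clebsch-Gordan formula gives
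\begin{equation}\label{CG}
R_{c-1}(X\otimes S_c)=\bigoplus_{j=0}^{c-1}R_j(X)\otimes S_{2j+1}.
\end{equation}

Let $V$ be the quadratic space over $\Q$ with basis $e_1,\dots,e_c$ and form $(e_a,e_b)=\delta_{a+b,c+1}$, and let $G=G_n=GSpin(V)$. We use the same letter for a group and for its points over a local field. The kernel of the projection $g\mapsto\bar g$ onto $SO(V)$ is $GL_1$. It acts on an irreducible representation $\pi$ by a character $\chi=\chi_\pi$. We write $\mathrm{sn}:G\to GL_1$ for the spinor norm. The dual group is $GSp_{2n}(\C)$ for odd $c$ and $GSO_{2n}(\C)$ for even $c$, and we view parameters as $2n$-dimensional representations. By convention $GSpin_0=GSpin_1=GL_1$ and $GSpin_2=GL_1\times GSpin_0$.

Levi subgroups are identified with products $GL_{n_1}\times\dots\times GL_{n_r}\times GSpin_{c'}$ as in \cite{AS}, so that $\mathrm{sn}$ restricts to $\det$ on each $GL_{n_i}$. Normalized induction is written $\sigma_1\times\dots\times\sigma_r\rtimes\pi'$. For even $c$ and $c'=0$ we allow both families of maximal isotropic subspaces. We put $\sigma^*=\widetilde\sigma\otimes(\chi\circ\det)$.

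A unipotent group over $\Q$ carries the measure given by a fixed rational basis of its Lie algebra and the self-dual measure for $\psi$. The letter $k$ denotes a totally imaginary number field, with ring of adeles $\A$. Global representations are underlined.

\section{Preliminaries}\label{Pre}

\subsection{Speh representations}

For an essentially square-integrable representation $\delta$ of a general linear group, let $\Delta_c(\delta)$ be the Langlands quotient of $\nu^{(c-1)/2}\delta\times\dots\times\nu^{(1-c)/2}\delta$. A \emph{Speh product} is a representation of $GL_{mc}$ of the form
$$\Delta=\Delta_c(\delta_1)\times\dots\times\Delta_c(\delta_d).$$
If $\sigma$ is the Langlands quotient of $\delta_1\times\dots\times\delta_d$, we denote this product by $\Delta_c(\sigma)$. For unitary generic $\sigma$ it is irreducible and independent of the order of the factors \cite[I.11]{MW1}.

Let $Y$ be a $\Z$-graded space of dimension $mc$ with an endomorphism $\theta$ of degree $-1$. Let $U_Y\subset GL(Y)$ be the unipotent group whose Lie algebra is spanned by the endomorphisms of positive degree. It has the character $\psi_\theta(\exp X)=\psi(\tr\theta X)$. We call $(Y,\theta)$ \emph{standard} if $Y$ consists of $m$ copies of $V$ in consecutive degrees and $\theta$ is the shift.

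\begin{proposition}[{\cite[Proposition 2, Theorem 4, \S3.1]{CFGoK}, \cite[Theorem A]{GGS}}]\label{speh}
Let $\Delta$ be a Speh product.
\begin{enumerate}
\item[(a)] If $\theta^m\neq0$, then $\Delta_{U_Y,\psi_\theta}=0$.
\item[(b)] If $(Y,\theta)$ is standard, then $\Delta$ has a non-zero $(U_Y,\psi_\theta)$-equivariant functional $\ell$, unique up to a scalar.
\item[(c)] If $\delta_i$ is replaced by $\nu^{\mu_i}\delta_i$, then $\ell$ is given by a Jacquet integral for $\re\mu$ in a cone. This integral extends to a polynomial in the $q^{\pm\mu_i}$, and it is a non-zero functional for every $\mu$.
\item[(d)] $\Delta$ is a quotient of a Speh product $\Delta_c(\rho_1)\times\dots\times\Delta_c(\rho_r)$, where the $\rho_i$ form the supercuspidal support of $\delta_1\times\dots\times\delta_d$.
\end{enumerate}
Over $\C$, where the $\delta_i$ are characters, (b) and (c) hold for continuous functionals, with holomorphic dependence on $\mu$.
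\end{proposition}

By uniqueness, $\ell$ is invariant under the diagonal copy of $SL(V)$.

Let $\underline\sigma$ be a unitary cuspidal representation of $GL_m(\A)$. Then $\Delta_c(\underline\sigma)=\otimes_v\Delta_c(\sigma_v)$ occurs in the discrete spectrum of $GL_{mc}$ \cite{MW1}. For standard $(Y,\theta)$, its $(U_Y,\psi_\theta)$-Fourier coefficient is non-zero \cite{JL,CFGK}, and it is the product of the local functionals $\ell_v$ \cite{CFGoK}.

\subsection{The second $L$-functions}

The Siegel Levi subgroups of $GSpin_{2m+1}$ and $GSpin_{2m}$ give Shahidi's factors $\gamma(s,\sigma,R_j\otimes\chi^{-1},\psi)$ for generic $\sigma$. They satisfy the global functional equation \cite[Theorem 3.5]{S2}. They depend only on the supercuspidal support of $\sigma$, and we use this to define them for all irreducible $\sigma$. By a theorem of She \cite{She}, which refines one of Henniart \cite{H2},
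\begin{equation}\label{second}
\gamma(s,\sigma,R_j\otimes\chi^{-1},\psi)=\gamma(s,r_j,\psi),\qquad\text{where } r_j=R_j(\phi_\sigma)\otimes\chi^{-1}.
\end{equation}

\subsection{Global functoriality}

Cai, Friedberg and Kaplan show in \cite{CFK2} that every irreducible representation $\pi$ of $G$ has a coarse transfer. This is a representation of $GL_{2n}$ whose Rankin-Selberg $\gamma$-factors are the doubling $\gamma$-factors of $\pi$. Let $\Phi_\pi$ be the semisimple representation of $W_F$ attached to its supercuspidal support. At an archimedean place let $\Phi_\pi$ be the Langlands parameter. The properties of the doubling $\gamma$-factors proved in \cite{CFK1} then take the following form.

\begin{theorem}[\cite{CFK1,CFK2}]\label{CFK}
\leavevmode
\begin{enumerate}
\item[(a)] One has $\Phi_{\widetilde\pi}=\Phi_\pi^\vee=\chi^{-1}\Phi_\pi$, $\det\Phi_\pi=\chi^n$ and $\Phi_{\pi\otimes|\mathrm{sn}|^x}=|\cdot|^x\Phi_\pi$.
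\item[(b)] If $\pi$ is a subquotient of $\sigma\rtimes\pi'$, then $\Phi_\pi=\phi_\sigma^{ss}\oplus\Phi_{\pi'}\oplus\phi_{\sigma^*}^{ss}$.
\item[(c)] For cuspidal $\underline\sigma$ and $\underline\pi$ and a large finite set of places $S$,
$$L^S(s,\underline\sigma\times\underline{\widetilde\pi})=\prod_{v\in S}\gamma(s,\phi_{\sigma_v}\otimes\Phi_{\pi_v}^\vee,\psi_v)\cdot L^S(1-s,\underline{\widetilde\sigma}\times\underline\pi).$$
\item[(d)] If $\sigma$ and $\pi$ are generic, $\gamma(s,\phi_\sigma\otimes\Phi_\pi,\psi)$ is Shahidi's $\gamma$-factor of $\sigma\times\pi$.
\end{enumerate}
\end{theorem}

We also need the usual globalization by Poincar\'e series \cite[Appendice 1]{H1}, in the following form.

\begin{lemma}\label{globalize}
Let $J$ be $GL_m$ or $G$, and let $v_0\neq v_1$ be finite places of $k$.
\begin{enumerate}
\item[(a)] Every unitary supercuspidal representation of $J(k_{v_0})$ is a component of a unitary cuspidal representation which is unramified at all other finite places.
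\item[(b)] Let $z\ne0$ belong to the Bernstein center of $J(k_{v_0})$. There is a unitary cuspidal representation, supercuspidal at $v_1$ and unramified at the finite places outside $\{v_0,v_1\}$, on whose component at $v_0$ the element $z$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(b) Unitary unramified twists are Zariski dense. So there are a unitary character $\omega$ of the central $GL_1$ and a function $f'\in C_c^\infty(J(k_{v_0}),\omega)$ with $f_{v_0}=zf'\neq0$. Since $\prod_{v<\infty}\mathcal O_v^\times$ embeds in $\A^\times/k^\times$, we can extend $\omega$ to a unitary Hecke character with prescribed restrictions to the units at the other finite places.

Using this central character, take a supercuspidal coefficient at $v_1$ and the unit of the spherical Hecke algebra at the remaining finite places. At infinity take a function of very small support modulo $GL_1$. At a suitable point, the Poincar\'e series of $\otimes f_v$ has a single non-zero term. It is therefore a non-zero cusp form in the image of $z$, and (b) follows.

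For (a), let $z$ be the idempotent of the supercuspidal block and treat $v_1$ like the other finite places. Then twist the resulting representation by an imaginary power of $|\det|$ or $|\mathrm{sn}|$.
\end{proof}

\section{$L$-functions from the Langlands-Shahidi method}\label{LS}

\subsection{The local coefficient}

Let $\mathbf V=\bigoplus_{i=-m}^mV_i$, where $V_i=\{v_i:v\in V\}$ is a copy of $V$ in degree $i$. Define a symmetric form and a skew endomorphism $\theta$ by
$$(v_i,v'_j)=(-1)^i\delta_{i+j,0}\,(v,v'),\qquad \theta v_i=v_{i-1}\ \ (i>-m),\qquad\theta v_{-m}=0.$$
Put $H=GSpin(\mathbf V)$. Let $U$ be the unipotent subgroup whose Lie algebra is the part of $\mathfrak{so}(\mathbf V)$ of positive degree, and let
\begin{equation}\label{psiU}
\psi_U(\exp X)=\psi(\tfrac12\tr\theta X).
\end{equation}
The subspace
$$Y=V_{-1}\oplus\dots\oplus V_{-m}=\ker\theta^m$$
is isotropic, and $(Y,\theta)$ is standard. Let $P=MN$ be its stabilizer, with $M=GL(Y)\times G$, and let $\bar N$ be the opposite unipotent radical. Then $U=U_Y\bar N$, and $\psi_U$ restricts to $\psi_\theta$ on $U_Y$. For $g\in G$ put
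$$\iota(g)=(\bar g\oplus\dots\oplus\bar g,\ g)\in M.$$
This element acts by $\bar g$ on every $V_i$. Hence it normalizes $U$ and fixes $\psi_U$.

For a Speh product $\Delta$ and a smooth representation $\pi$ of $G$, put $I(s)=i_P^H(\nu^s\Delta\otimes\pi)$. Consider the $\pi$-valued integral
\begin{equation}\label{lambda}
\lambda(f)=\int_{\bar N}(\ell\otimes1)(f(\bar n))\,\psi_U^{-1}(\bar n)\,d\bar n,\qquad f\in I(s).
\end{equation}
To give it a meaning, exhaust $U$ by an increasing sequence of compact open subgroups $U^{(j)}=U_Y^{(j)}\bar N^{(j)}$, and let $\lambda_j$ be the integral over $\bar N^{(j)}$.

\begin{theorem}[Heredity]\label{heredity}
For every $s$ and $f$ the sequence $\lambda_j(f)$ is eventually constant. Its limit $\lambda$ induces an isomorphism $I(s)_{U,\psi_U}\to\pi$, and $\lambda(\iota(g)f)=\pi(g)\lambda(f)$.
\end{theorem}

\begin{proof}
We regard $P\backslash H$ as the variety of isotropic subspaces $\Lambda$ of dimension $mc$. By the Bruhat decomposition, every $U$-orbit contains a graded $\Lambda$. We compute the $\psi_U$-coinvariants of the fibre of $I(s)$ at such a point, under its stabilizer in $U$.

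The unipotent radical $N_\Lambda$ of the stabilizer of $\Lambda$ in $H$ acts trivially on the fibre. Its Lie algebra is the graded space $\Lambda\wedge\Lambda^\perp$. So the coinvariants vanish unless $(\theta\Lambda,\Lambda^\perp)=0$, that is, unless $\theta\Lambda\subset\Lambda$.

Suppose that $\theta\Lambda\subset\Lambda$, and choose a graded Levi decomposition of the stabilizer. Then $U\cap GL(\Lambda)=U_\Lambda$. This group acts on the fibre through $\Delta$ alone, and $\psi_U$ restricts to the character defined by $\theta|_\Lambda$. By Proposition \ref{speh}(a), the coinvariants vanish unless $\theta^m\Lambda=0$. For reasons of dimension this forces $\Lambda=Y$.

The orbit of $Y$ is the open cell $P\bar N$. By the localization principle \cite[Theorem 6.9]{BZ} and the exactness of coinvariants, $I(s)$ has the same coinvariants as the subspace $C_c^\infty(\bar N)\otimes\Delta\otimes\pi$ of sections supported in this cell. Integration against $\psi_U^{-1}$ identifies the $\bar N$-coinvariants of that subspace with $\Delta\otimes\pi$. Proposition \ref{speh}(b) then shows that \eqref{lambda} identifies its $U$-coinvariants with $\pi$.

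Write $f=f_0+\sum_i(u_if_i-\psi_U(u_i)f_i)$ with $f_0$ supported in the open cell. As $\lambda_j$ is $(U^{(j)},\psi_U)$-equivariant, $\lambda_j(f)=\lambda(f_0)$ for large $j$. The last assertion can be checked on $f_0$. There it follows from a change of variables and the invariance of $\ell$ under $SL(V)$.
\end{proof}

\begin{remark}\label{poly}
Let $s$, $\Delta$ and $\pi$ vary by unramified twists of their inducing data, and let $f$ be a flat section. Each $\lambda_j(f)$ is a regular function on the torus of twists. This torus is the union of the Zariski closed sets on which $\lambda_j(f)=\lambda_{j+1}(f)=\cdots$, so it equals one of them. Hence $\lambda(f)$ is a regular function.
\end{remark}

Fix $w\in H(\Q)$ which acts on $\mathbf V$ by
$$v_{-i}\mapsto v_{m+1-i},\qquad v_i\mapsto(-1)^{m+1}v_{i-m-1}\quad(1\le i\le m),\qquad v_0\mapsto(-1)^mv_0 .$$
It normalizes $M$, exchanges $N$ and $\bar N$, preserves $(U_Y,\psi_\theta)$, and centralizes the factor $G$ of $M$. Let $I'(s)=i_P^H(w(\nu^s\Delta\otimes\pi))$. If $\pi$ is irreducible, this is the representation $I(-s)$ formed from $\pi$ and the Speh product of $\delta_d^*,\dots,\delta_1^*$. Formula \eqref{lambda}, with the same $\ell$, defines $\lambda':I'(s)\to\pi$.

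The intertwining operator
$$A(s):I(s)\to I'(s),\qquad A(s)f(x)=\int_Nf(w^{-1}ux)\,du,$$
is rational in $q^{-s}$ and is an isomorphism for generic $s$ \cite[IV]{Wa}. Theorem \ref{heredity} and Schur's lemma justify the following definition.

\begin{definition}
Let $\sigma$ and $\pi$ be irreducible and take $\Delta=\Delta_c(\sigma)$. The \emph{local coefficient} is the non-zero rational function of $q^{-s}$ such that
\begin{equation}\label{C}
\lambda=C(s,\sigma,\pi,\psi)\cdot\lambda'\circ A(s).
\end{equation}
\end{definition}

\begin{remark}\label{nonsplit}
So far we have not used that $V$ is split. The definition applies to every non-degenerate quadratic space over $F$.
\end{remark}

\subsection{Principal series}\label{PS}

In this subsection $F$ may also be $\C$. In that case \eqref{lambda} converges for $\re s\gg0$, since $\ell$ is continuous and the representations have moderate growth. We fix maximal compact subgroups with $\iota(K_G)\subset K_H$. For a $K_H$-finite flat section $f$, the vector $\lambda(f)$ then stays in a finite-dimensional subspace of $\pi$.

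Let $T$ be the maximal torus of $H$ which is diagonal in the basis $(e_a)_i$. Choose integers $y_1>\dots>y_c$ with $y_{c+1-a}=-y_a$, and give $(e_a)_i$ the bidegree $(h,y)=(i,y_a)$. Each root of $T$ then has a bidegree $(h,y)\ne(0,0)$, and $\theta$ has bidegree $(-1,0)$. The roots of $U$ are those with $h>0$. Write $U=U^+U^0U^-$ according to the sign of $y$. Let $L$ be the Levi subgroup whose roots are those with $y=0$. Since $\theta$ is a regular nilpotent element of its Lie algebra, $\psi_U$ is a generic character of its maximal unipotent subgroup $U^0$.

For $t>0$ let $U_t$ be the group whose roots satisfy $h+ty>1/2$. Formula \eqref{psiU} defines a character of $U_t$. For small $t$ we have $U_t=U$. For large $t$ we obtain the group $U_\infty$ generated by $U^0$ and all root groups with $y>0$. Let $\mathcal W_t$ be the space of functions on $H$ which are left $(U_t,\psi_U)$-equivariant and satisfy the following condition.
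\begin{itemize}
\item For $p$-adic $F$, they are right invariant under an open subgroup.
\item For $F=\C$, they are smooth, and all their right derivatives are $O(\|x\|^A)$ with one exponent $A$.
\end{itemize}
The next lemma is the exchange of roots, in the form used in \cite{GGS}.

\begin{lemma}\label{exchange}
The integral $EW(x)=\int_{U^-}W(ux)\,du$ converges as an iterated integral, in a suitable fixed order, and defines a map $E:\mathcal W_\infty\to\mathcal W_{0+}$. It preserves holomorphic families which satisfy the above conditions locally uniformly. For almost all $p$, if $\psi$ is unramified and $W$ is spherical, then $EW(1)=W(1)$.
\end{lemma}

\begin{proof}
The group $U_t$ changes at finitely many values of $t$. At such a value, let $\mathfrak a^\pm$ be the sum of the root spaces with $h+ty=1/2$ and $\pm y>0$. Then $U_{t\pm\varepsilon}=U_t\exp\mathfrak a^\pm$. For $W\in\mathcal W_{t+\varepsilon}$, $X\in\mathfrak a^-$ and $X'\in\mathfrak a^+$, a commutator computation gives
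\begin{equation}\label{comm}
W(\exp X\exp X'\cdot x)=\psi\big(\tfrac12\tr([\theta,X]X')\big)\,W(\exp X\cdot x).
\end{equation}
The space $\mathfrak a^-$ has $h>0$, so $\mathrm{ad}\,\theta$ is injective on it by the representation theory of $\mathfrak{sl}_2$. The image lies in the span of the root spaces opposite to those of $\mathfrak a^+$. Hence $X\mapsto\tr([\theta,X]\,\cdot\,)$ embeds $\mathfrak a^-$ into the dual of $\mathfrak a^+$.

For $p$-adic $F$, taking $X'$ small in \eqref{comm} shows that $X\mapsto W(\exp X\cdot x)$ has compact support. For $F=\C$, differentiating \eqref{comm} $r$ times in $X'$ gives
$$(1+\|X\|)^r\,|W(\exp X\cdot x)|\ll_r\|x\|^{Br}\,\|\exp X\cdot x\|^A,$$
with $A$ and $B$ independent of $r$. The same bound holds for the derivatives of $W$. In both cases, integration over $\mathfrak a^-$ maps $\mathcal W_{t+\varepsilon}$ to $\mathcal W_{t-\varepsilon}$, uniformly in families.

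Each root of $U^-$ occurs in exactly one of the spaces $\mathfrak a^-$, so the composite of these maps is $E$. In the unramified case, with $p$ large, \eqref{comm} shows that $W(\exp X)=0$ unless $X$ is integral. So no step changes the value at $1$.
\end{proof}

Let $B_G$ be the Borel subgroup of $G$ defined by $y>0$. Let $\pi$ be an irreducible subrepresentation of $i_{B_G}^G\eta$. The parameter of $\eta$, composed with the standard representation, is a sum of characters $\Phi=\bigoplus_{y_b\neq0}\eta_b$ with $\eta_b\eta_{c+1-b}=\chi$. Let $\sigma=\chi_1\times\dots\times\chi_m$ be an irreducible principal series, and take $\Delta=\Delta_c(\sigma)$. It is induced from the characters $\chi_i\circ\det$, which we number so that $\chi_i$ belongs to $GL(V_{-i})$.

\begin{proposition}\label{principal}
\leavevmode
\begin{enumerate}
\item[(a)] The maps $\lambda$ and $\lambda'$ continue meromorphically in $s$ and satisfy \eqref{C} with
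$$C=\kappa\cdot\gamma\big(s-\tfrac{c-1}2,\phi_\sigma\otimes\Phi^\vee,\psi\big)\prod_{j=0}^{c-1}\gamma(2s-j,r_j,\psi),$$
where
\begin{equation}\label{kappa}
\kappa=\kappa(s,\sigma,\pi)=\omega_\sigma(a_0)\,|a_0|^{ms}\,\omega_\pi(z_0)\,|d_0|^{1/2}.
\end{equation}
The numbers $a_0,d_0\in\Q^\times$ and the central element $z_0\in G(\Q)$ are independent of $F$, $\psi$, $\sigma$ and $\pi$.
\item[(b)] Suppose that $p$ lies outside a fixed finite set and that all data are unramified. If $f^\circ$ is spherical, then
$$\lambda(f^\circ)=L\big(s+\tfrac{c+1}2,\phi_\sigma\otimes\Phi^\vee\big)^{-1}\prod_{j=0}^{c-1}L(2s+1+j,r_j)^{-1}\cdot(\ell\otimes1)(f^\circ(1)).$$
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a formula for $\lambda$.} Define Borel subgroups $B_1,B_2\supset T$ by their sets of roots
$$\Sigma_1=\{h<0\}\cup\{h=0,\ y>0\},\qquad\Sigma_2=\{y>0\}\cup\{y=0,\ h<0\}.$$
Let $\varepsilon_{ia}$ be the weight of $(e_a)_{-i}$, for $0\le i\le m$. Then $I(s)$ embeds into $i_{B_1}^H\xi$. Here $\xi$ equals $\eta$ on $T\cap G$, and its component at $\varepsilon_{ia}$, for $i\geq1$, is
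$$x_{ia}=\chi_i\,|\cdot|^{s+a-(c+1)/2}.$$
Put $\xi_\alpha=\xi\circ\alpha^\vee$. We twist each $\chi_i$ by an auxiliary factor $|\cdot|^{\mu_i}$. Only roots with $h\neq0$ enter the operators below, and for those $\xi_\alpha$ depends non-trivially on $(s,\mu)$. So these operators are meromorphic in $(s,\mu)$.

For $(s,\mu)$ in a cone, the value at $1$ of the function $\lambda(f)\in i_{B_G}^G\eta$ is the absolutely convergent integral $\int_Uf(u)\psi_U^{-1}(u)\,du$. The integral over $U^+$ is the standard intertwining operator $J_{B_2|B_1}$. The integral over $U^0$ is the ordinary Jacquet integral $\mathrm{Jac}$ of $L$. Thus
\begin{equation}\label{EW}
\lambda(f)(1)=EW_f(1),\qquad W_f(x)=\mathrm{Jac}\big(x\cdot J_{B_2|B_1}f\big).
\end{equation}
The function $W_f$ belongs to $\mathcal W_\infty$ and is meromorphic in $(s,\mu)$, with locally uniform bounds away from its poles. For $F=\C$ this is \cite[10.1.6, 15.4.1]{W}.

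Applying \eqref{EW} and Lemma \ref{exchange} to the sections $\iota(g)f$, we obtain the continuation of $\lambda(f)$ in $(s,\mu)$. By Proposition \ref{speh}(c), this continuation is holomorphic and equal to \eqref{lambda} whenever $\re s$ is large in terms of $\mu$. It can therefore be restricted to $\mu=0$. The same argument applies to $\lambda'$.

\emph{Step 2: the functional equation.} Write $\gamma(\zeta)=\gamma(0,\zeta,\psi)$ for a character $\zeta$. Let $\approx$ denote equality up to a factor $\xi(t_0)|d|^{1/2}$, with $t_0\in T(\Q)$ and $d\in\Q^\times$ independent of $F$, $\psi$ and $\xi$. Such factors absorb changes of rational Weyl representatives and of rational bases.

The element $w$ lies in $L$. Put $B_i'=w^{-1}B_iw$. Then $A(s)$ is $J_{B_1'|B_1}$ followed by left translation by $w$. The roots of $B_1$ which are not roots of $B_1'$ are those of $N$. Among these, the roots of $B_2'$ are those with $y>0$. On the other hand, the passage from $B_1$ through $B_2$ to $B_2'$ crosses no wall twice. The product formula for intertwining operators, with the Plancherel factor of $SL_2$, gives
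$$J_{B_2'|B_1'}J_{B_1'|B_1}\approx\prod_{\alpha\in N,\ y>0}\frac{\gamma(\xi_\alpha|\cdot|)}{\gamma(\xi_\alpha)}\cdot J_{B_2'|B_2}J_{B_2|B_1}.$$
The operator $J_{B_2'|B_2}$ is induced from $L$. By \cite{J} and \cite[\S3]{S1}, the ordinary local coefficient of $w$ in $L$ is $\approx\prod_{\alpha\in N,\,y=0}\gamma(\xi_\alpha)$. Hence $W_f=C\cdot W_{A(s)f}$ as functions on $H$, where
\begin{equation}\label{roots}
C\approx\prod_{\alpha\in N,\ y=0}\gamma(\xi_\alpha)\prod_{\alpha\in N,\ y>0}\frac{\gamma(\xi_\alpha)}{\gamma(\xi_\alpha|\cdot|)}.
\end{equation}
Applying $E$ gives \eqref{C}.

\emph{Step 3: evaluation of \eqref{roots}.} Since $x_{ia}|\cdot|=x_{i,a+1}$, the product telescopes when $a$ varies and the other indices are fixed. There are three kinds of roots.

(i) Let $\alpha=\varepsilon_{ia}-\varepsilon_{0b}$ with $y_b\ne0$. Then $\xi_\alpha=x_{ia}\eta_b^{-1}$. We have $y>0$ for $a<b$ and $y=0$ for $a=b$. The contribution is
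$$\gamma(x_{i1}\eta_b^{-1})=\gamma\big(s-\tfrac{c-1}2,\chi_i\eta_b^{-1},\psi\big).$$

(ii) Let $\alpha=\varepsilon_{ia}+\varepsilon_{i'b}$ with $1\le i<i'$. Then $\xi_\alpha=x_{ia}x_{i'b}\chi^{-1}$. We have $y>0$ for $a+b\le c$ and $y=0$ for $a+b=c+1$. The contribution is $\gamma(2s-j,\chi_i\chi_{i'}\chi^{-1},\psi)$ with $j=c-b$. So each $j$ with $0\le j<c$ occurs once.

(iii) Let $\alpha=\varepsilon_{ia}+\varepsilon_{ib}$ with $a<b$. For odd $c$ we count the short root $\varepsilon_{ib}$, which has $\xi_\alpha=x_{ib}^2\chi^{-1}$, as the case $a=b$. For $b>c/2$ the computation is as in (ii). For $b\le c/2$ the string ends before $y=0$ is reached. This leaves an extra denominator $\gamma(2s-j,\chi_i^2\chi^{-1},\psi)$, with $j=c+1-2b$ for even $c$ and $j=c-2b$ for odd $c$. These denominators cancel exactly the terms with odd $j$.

Together, (ii) and (iii) give $\prod_j\gamma(2s-j,r_j,\psi)$.

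\emph{Step 4: the factor $\kappa$.} The factor hidden in \eqref{roots} has the form
$$\prod_i\chi_i(a_i)|a_i|^s\cdot\eta(z_0)\,|d_0|^{1/2},$$
with fixed $a_i,d_0\in\Q^\times$ and $z_0\in(T\cap G)(\Q)$. Take $F=\Q_p$ and unitary characters in general position. Permuting the $\chi_i$, or moving $\eta$ by the Weyl group of $G$, does not change $\Delta$, $\pi$ or the product of $\gamma$-factors. Hence all the $a_i$ are equal and $z_0$ is fixed by the Weyl group. Thus $\alpha^\vee(\alpha(z_0))=1$ for each root $\alpha$ of $G$. The derived group of $G$ is simply connected, so coroots are injective and $z_0$ is central. This proves (a).

\emph{Step 5: unramified data.} Normalize $f^\circ$ to take the value $1$ at $1$ in $i_{B_1}^H\xi$, and put $L(\zeta)=L(0,\zeta)$. By \eqref{EW}, Lemma \ref{exchange} and the formulas of Gindikin-Karpelevich and Casselman-Shalika \cite{CS},
$$\lambda(f^\circ)(1)=\prod_{h<0,\ y=0}\frac1{L(\xi_\alpha|\cdot|)}\prod_{h<0,\ y<0}\frac{L(\xi_\alpha)}{L(\xi_\alpha|\cdot|)}.$$
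The roots of $GL(Y)$ give a factor independent of $s$. Letting $\re s\to\infty$ shows that it is the value at $1$ of $(\ell\otimes1)(f^\circ(1))$.

The product over the roots of $N$ telescopes towards $a=c$. Roots of kind (i) give $L(s+\frac{c+1}2,\chi_i\eta_b^{-1})^{-1}$. Roots of kind (ii) give $L(2s+b,\chi_i\chi_{i'}\chi^{-1})^{-1}$ for $1\le b\le c$. For kind (iii) we now fix the smaller index $b$. The strings with $b>(c+1)/2$ contain no root with $y=0$. They leave the extra numerators $L(2s+2l,\chi_i^2\chi^{-1})$ for $1\le l\le n$, which cancel the terms with odd $j=b-1$. Both sides of (b) are spherical vectors of $i_{B_G}^G\eta$, and we have shown that they agree at $1$.
\end{proof}

\subsection{Local factors and the global functional equation}

As in \cite{S2}, we isolate the first $\gamma$-factor by dividing the local coefficient by factors which are already defined.

\begin{definition}\label{def:factors}
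Let $\sigma$ and $\pi$ be irreducible admissible representations of $GL_m$ and $G$. With $\kappa$ as in \eqref{kappa}, define $\gamma(s,\sigma\times\widetilde\pi,\psi)$ by
$$C(s,\sigma,\pi,\psi)=\kappa(s,\sigma,\pi)\,\gamma\big(s-\tfrac{c-1}2,\sigma\times\widetilde\pi,\psi\big)\prod_{j=0}^{c-1}\gamma(2s-j,\sigma,R_j\otimes\chi^{-1},\psi).$$
For tempered $\sigma$ and $\pi$, let $L(s,\sigma\times\pi)^{-1}$ be the polynomial in $q^{-s}$ with constant term $1$ and the same zeros as $\gamma(s,\sigma\times\pi,\psi)$. Twists by $\nu^x$ and $|\mathrm{sn}|^x$ shift $s$ by $x$.

In general, write $\sigma$ and $\pi$ as the Langlands quotients of $\sigma_1\times\dots\times\sigma_d$ and $\delta_1\times\dots\times\delta_r\rtimes\pi_0$, and put
$$L(s,\sigma\times\pi)=\prod_jL(s,\sigma_j\times\pi_0)\prod_{i,j}L(s,\sigma_j\times\delta_i)L(s,\sigma_j\times\delta_i^*).$$
If $\pi_0$ is a character of a torus, its factor is Shahidi's. Finally define $\epsilon$ by
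$$\gamma(s,\sigma\times\pi,\psi)=\epsilon(s,\sigma\times\pi,\psi)\,L(1-s,\widetilde\sigma\times\widetilde\pi)/L(s,\sigma\times\pi).$$
\end{definition}

A different lift $w$, or a different rational basis, multiplies $C$ and $\kappa$ by the same factor. So the definition does not depend on these choices.

\begin{theorem}[Global Functional Equation]\label{GFE}
Let $\underline\sigma$ and $\underline\pi$ be unitary cuspidal representations of $GL_m(\A)$ and $G(\A)$, and let $S$ be a large finite set of places. Then
$$\prod_{v\in S}C(s,\sigma_v,\pi_v,\psi_v)=\frac{L^S(s-\frac{c-1}2,\underline\sigma\times\underline{\widetilde\pi})}{L^S(1-s+\frac{c-1}2,\underline{\widetilde\sigma}\times\underline\pi)}\ \prod_{j=0}^{c-1}\frac{L^S(2s-j,r_j)}{L^S(1-2s+j,r_j^\vee)}.$$
\end{theorem}

\begin{proof}
Let $f=\otimes f_v$ be a $K$-finite flat section of the representation induced from $\nu^s\Delta_c(\underline\sigma)\otimes\underline\pi$, spherical outside $S$. Let $\mathcal E(f)$ be its Eisenstein series. Consider the function
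$$\mathcal F(f)(g)=\int_{U(k)\backslash U(\A)}\mathcal E(f)(u\,\iota(g))\,\psi_U^{-1}(u)\,du,\qquad g\in G(\A).$$
For $\re s\gg0$ we unfold it over $P(k)\backslash H(k)/U(k)$. The term of a graded subspace $\Lambda$ contains an inner integral over the adelic quotient of the stabilizer of $\Lambda$ in $U$. At any finite place, this inner integral factors through the coinvariants of the fibre at $\Lambda$. By the proof of Theorem \ref{heredity}, it vanishes unless $\Lambda=Y$.

The term of $Y$ is the adelic version of \eqref{lambda}, where $\ell$ is the Fourier coefficient of $\Delta_c(\underline\sigma)$. So $\mathcal F(f)$ is the cusp form $\otimes_v\lambda_v(f_v)\in\underline\pi$. By Proposition \ref{principal}(b),
$$\mathcal F(f)=\mathcal L(s)^{-1}\bigotimes_{v\in S}\lambda_v(f_v)\otimes\varphi^S,$$
where $\varphi^S$ is the spherical vector outside $S$ and
$$\mathcal L(s)=L^S\big(s+\tfrac{c+1}2,\underline\sigma\times\underline{\widetilde\pi}\big)\prod_jL^S(2s+1+j,r_j).$$
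This identity takes place in a finite-dimensional subspace of $\underline\pi$, and it continues to all $s$. For sections of $I'(s)$ it holds with $\lambda_v'$, and with the function $\mathcal L'(s)$ obtained by dualizing and replacing $s$ by $-s$.

By the Gindikin-Karpelevich formula and \eqref{CG}, the intertwining operators outside $S$ multiply the spherical section by
$$\mathcal L(s)^{-1}\,L^S\big(s-\tfrac{c-1}2,\underline\sigma\times\underline{\widetilde\pi}\big)\prod_jL^S(2s-j,r_j).$$
Now use $\mathcal E(f)=\mathcal E(A(s)f)$ \cite{MW2}, choosing $f$ with $\lambda_v(f_v)\neq0$ for $v\in S$. The result follows from \eqref{C} at these places. At the complex places, \eqref{C} holds by Proposition \ref{principal}(a).
\end{proof}

\section{The equality of $L$-functions and Langlands parameters}\label{LP}

\subsection{The equality of $\gamma$-factors}

\begin{theorem}\label{gamma}
For all irreducible admissible representations $\sigma$ of $GL_m$ and $\pi$ of $G$,
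$$\gamma(s,\sigma\times\pi,\psi)=\gamma(s,\phi_\sigma\otimes\Phi_\pi,\psi).$$
\end{theorem}

\begin{proof}
Let $C^{\rm Ar}$ be the right hand side of the formula in Proposition \ref{principal}(a), with $\Phi=\Phi_\pi$. By \eqref{second} and Theorem \ref{CFK}(a), we must prove that $C=C^{\rm Ar}$.

Choose $k$ and $v_0$ with $k_{v_0}=F$. The characters $\psi_{v_0}$ which come from $k\backslash\A$ are dense among the characters $\psi(a\,\cdot)$, $a\in F^\times$. Both sides are locally constant in $a$. For $C$ this holds because the change of $\psi_U$ is a conjugation by the element which acts by $a^{i}$ on $V_i$, and the commutator of that element with $w$ is central in $M$. We may therefore assume that $\psi=\psi_{v_0}$.

Suppose first that $\sigma$ and $\pi$ are unitary and supercuspidal. Globalize them by Lemma \ref{globalize}(a). For $v\neq v_0$, the representation $\sigma_v$ is an irreducible principal series, and $\pi_v$ embeds into a principal series with parameter $\Phi_{\pi_v}$. So $C_v=C_v^{\rm Ar}$ by Proposition \ref{principal}.

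For large $S$ we have $\prod_{v\in S}\kappa_v=1$, because $a_0$, $d_0$ and $z_0$ are rational. Theorem \ref{GFE}, Theorem \ref{CFK}(c) and the functional equations of the second $L$-functions now give
\begin{equation}\label{product}
\prod_{v\in S}C_v=\prod_{v\in S}C_v^{\rm Ar}.
\end{equation}
Hence $C=C^{\rm Ar}$ in this case.

In general, $\pi$ is a quotient of some $\tau_1\times\dots\times\tau_l\rtimes\pi_0$ with supercuspidal factors. By Proposition \ref{speh}(d), $\Delta_c(\sigma)$ is a quotient of some $\Delta_c(\rho_1)\times\dots\times\Delta_c(\rho_r)$ with supercuspidal $\rho_i$. Let $\mathcal X_1$ and $\mathcal X_2$ be the tori of unramified twists of $(\rho_i)$ and of $(\tau_j,\pi_0)$. By Remark \ref{poly} and Theorem \ref{CFK}(a),(b), both sides of
\begin{equation}\label{family}
\lambda(f)=C^{\rm Ar}\cdot\lambda'(A(s)f)
\end{equation}
are rational in $q^{-s}$ and on $\mathcal X_1\times\mathcal X_2$, for flat sections $f$.

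Fix a finite place $v_1\neq v_0$. Call a point of $\mathcal X_i$ automorphic if the corresponding induced representation of $GL_m$ or $G$ is irreducible and is the component at $v_0$ of a cuspidal representation as in Lemma \ref{globalize}(b). Automorphic points are Zariski dense. Otherwise some non-zero element of the center of the Bernstein block would vanish at all of them and on the locus of reducibility, against that lemma.

At a pair of automorphic points we know that $C_v=C_v^{\rm Ar}$ for all $v\neq v_0$, the place $v_1$ being covered by the supercuspidal case. So \eqref{product} proves \eqref{family} at that pair. Hence \eqref{family} holds identically.

At any point of $\mathcal X_1\times\mathcal X_2$, both sides of \eqref{family} are regular for $\re s\gg0$. We may thus specialize to the original point. The maps $\lambda$, $\lambda'$ and $A(s)$ are compatible with quotients of the inducing data, since $\ell$ factors through $\Delta_c(\sigma)$ by uniqueness. This gives $C=C^{\rm Ar}$ for $(\sigma,\pi)$.
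\end{proof}

\subsection{Langlands parameters: supercuspidal case}

For a representation $X$ of $W_F$ put $D(X)=\gamma(0,X,\psi)\gamma(0,X^\vee,\psi)$. Let $\sim$ denote equality up to a monomial in $q^{-s}$. Since $\gamma(0,X^\vee,\psi)=\pm\gamma(1,X,\psi)^{-1}$, we have
\begin{equation}\label{telescope}
D(X\otimes S_l^{ss})=\pm\gamma\big(\tfrac{1-l}2,X,\psi\big)\,\gamma\big(\tfrac{1-l}2,X^\vee,\psi\big).
\end{equation}
Write $\mathfrak n(X)=(X\otimes\Phi_\pi^\vee)\oplus(R_{c-1}(X)\otimes\chi^{-1})$.

\begin{lemma}\label{plancherel}
Let $\rho$ and $\pi$ be unitary supercuspidal representations of $GL_m$ and $G$. Harish-Chandra's $\mu$-function satisfies $\mu(\nu^s\rho\otimes\pi)\sim D(\mathfrak n(|\cdot|^s\phi_\rho))$.
\end{lemma}

The corresponding formulas for $c\le1$, and for maximal Levi subgroups of general linear groups, follow from \cite[Corollary 3.6]{S2}, from \eqref{second} and from the local Langlands correspondence for $GL_m$.

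\begin{proof}
Let $e(s)$ be the quotient of the two sides, and put $X=|\cdot|^s\phi_\rho\otimes S_c^{ss}$. Take $\Delta=\Delta_c(\rho)$. The composite of $A(s)$ with the intertwining operator in the other direction is a scalar $j(s)$. By \eqref{C}, Theorem \ref{gamma}, \eqref{CG} and \eqref{telescope},
$$j(s)^{-1}\sim C(s,\rho,\pi,\psi)\,C(-s,\rho^*,\pi,\psi)\sim D(\mathfrak n(X)).$$
On the other hand, $\Delta$ embeds into $\nu^{(1-c)/2}\rho\times\dots\times\nu^{(c-1)/2}\rho$. The product formula \cite[IV.3]{Wa} therefore gives
$$j(s)^{-1}\sim D(\mathfrak n(X))\prod_{a=1}^ce\big(s+a-\tfrac{c+1}2\big).$$
So the last product has no zeros or poles. If $e$ had any, one with largest real part could not cancel in this product. Hence $e\sim1$.
\end{proof}

\begin{theorem}\label{sc}
Let $\pi$ be a unitary supercuspidal representation of $G$. There is a discrete Langlands parameter $\phi_\pi:W_F'\to{}^LG$, with similitude character $\chi$, such that $\phi_\pi^{ss}=\Phi_\pi$.
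\end{theorem}

\begin{proof}
Fix a unitary supercuspidal $\rho$. For real $x$, let $u(x)$ be the multiplicity of $|\cdot|^x\phi_\rho$ in $\Phi_\pi$. Let $b\in\{0,1\}$ be the multiplicity of $\chi$ in $R_{c-1}(\phi_\rho)$.

By theorems of Harish-Chandra and Silberger \cite{Si}, the divisor of $\mu(\nu^s\rho\otimes\pi)$ on the real line is $2[0]-[x_\rho]-[-x_\rho]$ for some $x_\rho\geq0$. Moreover $x_\rho=0$ unless $\rho\cong\rho^*$. Comparing divisors in Lemma \ref{plancherel}, we get
$$\sum_x\big(2u(x)-u(x-1)-u(x+1)\big)[x]+b\big(2[0]-[\tfrac12]-[-\tfrac12]\big)=2[0]-[x_\rho]-[-x_\rho].$$
The first sum has degree zero on each coset of $\Z$. Hence $x_\rho\in\frac b2+\Z$. A finitely supported function is determined by its second differences. So $u(x)=\max(x_\rho-|x|,0)$ on $x_\rho+\Z$, and $u(x)=0$ elsewhere. This says that $\Phi_\pi=\phi_\pi^{ss}$ for
$$\phi_\pi=\bigoplus_\rho\phi_\rho\otimes(S_{2x_\rho-1}\oplus S_{2x_\rho-3}\oplus\cdots),$$
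where only terms of positive dimension are kept.

If $\rho$ contributes, then $\rho\cong\rho^*$, so $\phi_\rho$ preserves a non-degenerate form with multiplier $\chi$. Let $c$ be odd. The form is symmetric exactly when $b=1$, and this is exactly when the $S_a$ which occur have even dimension. So every summand of $\phi_\pi$ is symplectic with multiplier $\chi$. For even $c$, the same argument shows that every summand is orthogonal, and $\det\Phi_\pi=\chi^n$ shows that the image lies in $GSO_{2n}(\C)$. The summands are distinct, so $\phi_\pi$ is discrete.
\end{proof}

\subsection{The equality of $L$-functions: general case}

\begin{proposition}\label{ds}
Theorem \ref{sc} holds for every discrete series representation $\pi$ of $G$.
\end{proposition}

\begin{proof}
We follow Heiermann \cite{He2}. Let $\pi_{sc}=\tau_1\otimes\dots\otimes\tau_r\otimes\pi_0$ be in the supercuspidal support of $\pi$, where $\pi_0$ belongs to $GSpin_{c'}$ with $c'\ne2$. By Theorems \ref{CFK}(b) and \ref{sc}, $\Phi_\pi$ factors through the dual Levi subgroup. Let $\mathfrak g$ be $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n}$, and let $\mathfrak m$ be the corresponding Levi subalgebra. For a representation $\mathfrak x$ of $W_F$, let $o(\mathfrak x)$ be the multiplicity of $|\cdot|$ minus the multiplicity of the trivial character.

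Each $\tau_i$ contributes $-1$ to $o(\mathfrak m)$. The factor $\pi_0$ contributes $0$, because its parameter is discrete. Thus $o(\mathfrak m)=-r$.

By the product formula and Lemma \ref{plancherel}, the order of the pole of the $\mu$-function at $\pi_{sc}$ is $o(\mathfrak g/\mathfrak m)$. Here the order is the number of polar hyperplanes minus the number of zero hyperplanes, counted with multiplicity. By \cite[Corollaire 8.7]{He1}, this order equals the parabolic rank $r$ at the supercuspidal support of a discrete series representation. Hence $o(\mathfrak g)=0$.

So the centralizer of $\Phi_\pi$ in the derived dual group has the same dimension as the $|\cdot|$-eigenspace of $\mathfrak g$. It acts on this eigenspace with finitely many orbits \cite[\S4]{V}. A point of the open orbit therefore has finite stabilizer. Together with $\Phi_\pi$, this point defines the required discrete parameter.
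\end{proof}

A discrete parameter with unitary similitude character is bounded on $W_F$. Now let $\pi$ be irreducible with $\chi$ unitary. It is a quotient of $\delta_1\times\dots\times\delta_r\rtimes\pi_0$, where $\pi_0$ is a discrete series representation and the $\delta_i$ are essentially square-integrable with decreasing non-negative exponents. Put
\begin{equation}\label{phi}
\phi_\pi=\phi_{\pi_0}\oplus\bigoplus_i(\phi_{\delta_i}\oplus\phi_{\delta_i^*}).
\end{equation}
This takes values in a Levi subgroup of ${}^LG$, and $\phi_\pi^{ss}=\Phi_\pi$ by Theorem \ref{CFK}(b). If $\pi$ is tempered, then $\phi_\pi$ is bounded, and so it is determined by $\Phi_\pi$. The uniqueness in the Langlands classification now shows that \eqref{phi} is well defined as a $2n$-dimensional representation, and that $\phi_{\widetilde\pi}=\phi_\pi^\vee$. We extend the definition to all $\pi$ by $\phi_{\pi\otimes|\mathrm{sn}|^x}=|\cdot|^x\phi_\pi$.

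\begin{theorem}\label{main}
For all irreducible admissible representations $\sigma$ of $GL_m$ and $\pi$ of $G_n$, the $\gamma$-, $L$- and $\epsilon$-factors of Definition \ref{def:factors} are the Artin factors of $\phi_\sigma\otimes\phi_\pi$. If $\sigma$ and $\pi$ are generic, they are Shahidi's factors.
\end{theorem}

\begin{proof}
The assertion on $\gamma$-factors is Theorem \ref{gamma}, since $\phi_\pi^{ss}=\Phi_\pi$.

Let $\sigma$ and $\pi$ be tempered. Then $\phi=\phi_\sigma\otimes\phi_\pi$ is bounded. The poles of $L(s,\phi)$ lie in $\re s\le0$, and those of $L(1-s,\phi^\vee)$ lie in $\re s\ge1$. So there is no cancellation in $\gamma(s,\phi,\psi)$, and $L(s,\sigma\times\pi)=L(s,\phi)$. For general $\sigma$ and $\pi$, the product in Definition \ref{def:factors} matches the decomposition \eqref{phi} term by term. The equality of $\epsilon$-factors follows.

For generic $\sigma$ and $\pi$, the $\gamma$-factor is Shahidi's by Theorem \ref{CFK}(d). The Langlands data of generic representations are generic, and his $L$- and $\epsilon$-factors are obtained from the $\gamma$-factors by the rules of Definition \ref{def:factors}. Hence they agree with ours.
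\end{proof}

This proves Theorem A. Together with Theorem \ref{heredity} and \eqref{second}, it also proves Theorem A$'$.

\end{document}
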